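\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\bt}{\mathbin{\overline{\boxtimes}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The discrete spectrum of metaplectic covers of $\GL_r$]{Multiplicity one and the residual spectrum for metaplectic covers of $\GL_r$}
\author{Claude}
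\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the genuine discrete automorphic spectrum of the Kazhdan--Patterson and Savin covers of $\GL_r$, of any degree and over any number field containing the required roots of unity. First, we show that the cuspidal support of a discrete representation is a segment, which extends the theorem of M\oe glin and Waldspurger to these covers. Next, we prove multiplicity one and strong multiplicity one for the whole discrete spectrum. Finally, we use highest Bernstein--Zelevinsky derivatives to show that the step of each segment is the reciprocal of an integer, and to compute the wavefront sets of the local components. Neither the trace formula nor uniqueness of Whittaker models is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $F$ be a number field with ad\`ele ring $\A$. Write $G_r=\GL_r$ and $\nu=|\det|$. Two theorems describe the discrete automorphic spectrum of $G_r$. The first, due to Shalika, Piatetski-Shapiro and Jacquet--Shalika \cite{Sha74,PS79,JS81}, says that a cuspidal representation occurs once and is determined by almost all of its local components. The second, conjectured by Jacquet \cite{Jac84} and proved by M\oe glin and Waldspurger \cite{MW89}, says that
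\begin{equation}\label{E:MW}
L^2_{\rm disc}(G_r)=\bigoplus_{r=lr_0}\ \bigoplus_{\rho}\ \mathrm{Speh}(\rho,l).
\end{equation}
Here $\rho$ runs over the cuspidal representations of $G_{r_0}$, and $\mathrm{Speh}(\rho,l)$ is the residue of the Eisenstein series attached to $\rho\nu^{(l-1)/2}\otimes\dots\otimes\rho\nu^{(1-l)/2}$. The proofs of both theorems rest on the uniqueness of Whittaker models.

Suppose that $F$ contains the group $\mu_n$ of all $n$-th roots of unity, and let $\ol{G_r}$ be an $n$-fold metaplectic cover of $G_r(\A)$. Whittaker models are then no longer unique, and the analogues of the two theorems have been known only in part. Flicker \cite{Fli80} treated $r=2$ by the trace formula. Kazhdan and Patterson \cite{KP84} constructed the theta representations, which are residues with $r_0=1$. Flicker and Kazhdan \cite{FK86} proved multiplicity one and rigidity for cuspidal representations subject to local conditions, and Mezo \cite{Mez02} compared trace formulas under coprimality assumptions on $n$. Residues attached to cuspidal representations of higher rank were studied by Suzuki \cite{Suz98}. They enter Kaplan's doubling construction \cite{Kap19}, under conjectures on the cuspidal data. To our knowledge, multiplicity one for all cuspidal representations and the classification of the residual spectrum have both been open for general $r$ and $n$.

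The local theory is further advanced. Kaplan, Lapid and Zou \cite{KLZ23} classified the irreducible genuine representations by multisegments, and Gao, Wang and Zou \cite{GWZ26} computed their wavefront sets in the tame case. The latter work shows that Bernstein--Zelevinsky theory survives the loss of uniqueness. An extended tensor product handles the non-commuting blocks of a Levi subgroup. A duality between a representation and its highest derivative then ties the amount cut from a segment to the step $1/n(\rho)$ of that segment. Our aim is to carry this method to the global setting.

\subsection{Main result}

Throughout, $\ol{G_r}$ is a Kazhdan--Patterson cover or a Savin cover. Put $N=n$ in the first case and $N=n/\gcd(n,2)$ in the second. A \emph{twist} of a representation is its product with $\chi\circ\det$, where $\chi$ is a Hecke character with $\chi^N=1$. Discrete representations are irreducible subspaces of the genuine $L^2$-space with a unitary character of the split centre.

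\begin{thm}\label{T:1}
The genuine discrete spectrum of $\ol{G_r}$ is multiplicity free. If $\pi$ and $\pi'$ are discrete representations with $\pi_v\simeq\pi'_v$ for almost all $v$, then $\pi=\pi'$.
\end{thm}

We group the unitary cuspidal representations into \emph{types} according to their Satake parameters (\S\ref{S:types}). By the case $l=1$ of the next theorem, a type is the set of twists of one representation.

\begin{thm}\label{T:2}
To each cuspidal type $\tau$ of $\ol{G_{r_0}}$ is attached an integer $n(\tau)$, with $1\le n(\tau)\le r_0N$, such that the following hold.
\begin{enumerate}
\item For every $l\ge1$, the Eisenstein series on $\ol{G_{lr_0}}$ attached to $l$ copies of $\tau$ have non-zero square-integrable multi-residues at
\[
\frac1{n(\tau)}\Big(\frac{l-1}2,\frac{l-3}2,\dots,\frac{1-l}2\Big).
\]
Their closed span $\cD(\tau,l)$ is the direct sum of the distinct twists of one irreducible representation.
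\item One has
\[
L^2_{\rm disc}(\ol{G_r})=\bigoplus_{r=lr_0}\ \bigoplus_\tau\ \cD(\tau,l).
\]
\end{enumerate}
\end{thm}

This is the extension of \eqref{E:MW} to covers. The integer $n(\tau)$ is the global counterpart of the local invariant $n(\rho)$, and it has the following meaning.

\begin{thm}\label{T:3}
Let $\pi\subset\cD(\tau,l)$ be irreducible. Then $\pi$ has a non-zero Whittaker coefficient if and only if $l\le n(\tau)$. Write $l=a\,n(\tau)+b$ with $0\le b<n(\tau)$. For every finite place $v\nmid n$,
\[
\WF(\pi_v)=\big\{\big((r_0\,n(\tau))^a,\ r_0b\big)\big\}.
\]
\end{thm}

We expect $n(\tau)$ to divide $N$, but we do not prove this; see \S\ref{S:remarks}.

The proof runs the local duality argument in both directions. The cuspidal support of a discrete representation is symmetric about its centre. In Section~\ref{S:support} we \emph{lengthen} the support by one cuspidal factor, using a pole which exists by positivity. The longer support must again be symmetric, and two symmetries force a segment. In Section~\ref{S:mult} the same pole shows that nearly equivalent discrete representations coincide up to twist. In Section~\ref{S:der} we \emph{shorten} the segment by taking the highest derivative, and this determines the step.

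Several ingredients are classical. The analytic continuation of $L$-functions through constant terms is due to Langlands \cite{Lan71}, and for covers to Gao \cite{Gao18}. The use of positivity and Landau's lemma follows \cite{JS81}. Lemma~\ref{L:divide} is an automorphic form of the Langlands classification, in the spirit of Franke \cite{Fra98}. Proposition~\ref{P:top} follows Langlands' volume computation \cite{Lan66}, and Lemma~\ref{L:unit} adapts an inequality of Bernstein \cite{Ber84}. The density argument in Lemma~\ref{L:depth} is modelled on Howe's treatment of singular forms \cite{How81}.

\section{Extended metaplectic tensor product and Satake parameters}

\subsection{Covers of $G_r$}

We use the Brylinski--Deligne covers \cite{BD01} attached to the bilinear form with $B(e_i,e_i)=2\ba$ and $B(e_i,e_j)=\bb$ for $i\ne j$, as in \cite[\S2.1]{GWZ26}. The Kazhdan--Patterson covers are those with $2\ba-\bb=-1$, and the Savin cover has $(\ba,\bb)=(-1,0)$. In both cases $N=n/\gcd(n,2\ba-\bb)$, and $n$ divides $N\bb$ and $2N\ba$. We fix $(\ba,\bb)$ and let $r$ vary. We also fix an embedding $\mu_n\subset\C^\times$, and all representations are genuine with respect to it. The group $G_r(F)$ and the unipotent subgroups are viewed as subgroups of $\ol{G_r}$. A bar denotes an inverse image in the cover.

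The inverse image of the upper left block $G_{r'}(\A)$ in $\ol{G_r}$ is $\ol{G_{r'}}$. We identify any other diagonal block with an upper left one by conjugating with a permutation matrix. Let $(\ ,\ )$ be the $n$-th Hilbert symbol. For $g,g'$ in different blocks, and for a scalar $z$ and any $g''\in G_r(\A)$, the commutators are
\begin{equation}\label{E:comm}
[g,g']=(\det g,\det g')^{\bb},\qquad [z,g'']=(z,\det g'')^{\kappa_r},\qquad \kappa_r=2\ba+(r-1)\bb .
\end{equation}
In particular, a different choice of permutation matrix changes the identification of a block only by a twist.

Let $M=G_{r_1}\times\dots\times G_{r_k}$ be a standard Levi subgroup. Let $A_M\simeq\R_{>0}^k$ be the group of positive real scalars in the blocks, placed at the archimedean places. It lifts uniquely to a central subgroup of $\ol M$. We write $\cH(M)$ for the genuine $L^2$-space on $M(F)\backslash\ol M$ with a given unitary character of $A_M$. The character is left out of the notation. For an irreducible $\pi\subset\cH(G_r)$, let $[\pi]$ be the closed span of its twists.

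\begin{lm}\label{L:twist}
Two twists of $\pi$ are either the same subspace of $\cH(G_r)$ or have different central characters. Hence $[\pi]$ is multiplicity free.
\end{lm}

\begin{proof}
Put $d=\gcd(n,\kappa_r)$. By \eqref{E:comm}, the scalars $t^{n/d}$ with $t\in\A^\times$ lift to central elements. Suppose that $\chi^N=1$ and that $\pi\chi$ has the same central character as $\pi$. Then $\chi^{rn/d}=1$. For the Savin cover $n/d=N$. For a Kazhdan--Patterson cover $\kappa_r=r\bb-1$, so $d$ is prime to $r$. In both cases $\chi^{n/d}=1$. By Kummer theory, $\chi=(x,\cdot)^{\kappa_r}$ for some $x\in F^\times$. By \eqref{E:comm}, right translation by the rational scalar $x^{\pm1}$ is multiplication by $\chi\circ\det$. Thus $\pi\chi=\pi$.
\end{proof}

\subsection{Extended metaplectic tensor product}

We give a global version of the construction of \cite[\S2.3]{GWZ26}. A related construction is due to Takeda \cite{Tak16}. Put
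\[
G_r^\flat=\{g\in G_r(\A):\det g\in F^\times\A^{\times N}\},\qquad M^\flat=G_{r_1}^\flat\times\dots\times G_{r_k}^\flat .
\]
The group $M^\flat$ is closed and normal in $M(\A)$, with compact abelian quotient, and it contains $M(F)A_M$. The characters of the quotient are the products $\prod_i\chi_i(\det m_i)$ with $\chi_i^N=1$. By \eqref{E:comm} and Hilbert reciprocity, the blocks of $\ol{M^\flat}$ commute. Therefore
\[
\cH(M)=\Ind_{\ol{M^\flat}}^{\ol M}\,\cH(M^\flat),\qquad \cH(M^\flat)=\cH(G_{r_1}^\flat)\,\widehat\otimes\cdots\widehat\otimes\,\cH(G_{r_k}^\flat).
\]
A closed invariant subspace $\cV\subset\cH(M)$ is \emph{saturated} if it is stable under multiplication by the characters of $M(\A)/M^\flat$. By Mackey's imprimitivity theorem, the saturated subspaces are exactly the spaces $\Ind\,\cV^\flat$, where $\cV^\flat\subset\cH(M^\flat)$ is closed and invariant. For saturated $\cV_i\subset\cH(G_{r_i})$ we define
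\[
\cV_1\bt\cdots\bt\cV_k=\Ind_{\ol{M^\flat}}^{\ol M}\big(\cV_1^\flat\,\widehat\otimes\cdots\widehat\otimes\,\cV_k^\flat\big)\subset\cH(M).
\]
The \emph{restrictions} of a function $\Phi$ on $\ol M$ to the $i$-th block are the functions $g\mapsto\Phi(gm)$ on $\ol{G_{r_i}}$, for $m\in\ol M$. They are automorphic forms if $\Phi$ is one. Automorphic forms need not be $K$-finite unless we say so.

\begin{lm}\label{L:EMTP}
\begin{enumerate}
\item The product $\bt$ is non-zero if its factors are. It distributes over orthogonal direct sums. Conjugation by a block permutation permutes its factors.
\item A square-integrable automorphic form lies in $\cV_1\bt\cdots\bt\cV_k$ if and only if, for each $i$, its restrictions to the $i$-th block lie in $\cV_i$.
\item The cuspidal spectrum of $\ol M$ is the product of the cuspidal spectra of the blocks. If the $\pi_i$ are discrete, then $[\pi_1]\bt\cdots\bt[\pi_k]$ lies in the discrete spectrum.
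\end{enumerate}
\end{lm}

\begin{proof}
A form $\Phi$ lies in $\Ind\,\cV^\flat$ exactly when every $\Phi(\,\cdot\,m)|_{\ol{M^\flat}}$ lies in $\cV^\flat$. So (1), (2) and the first part of (3) reduce to the same statements for $\ol{M^\flat}$, where the product is an ordinary tensor product. For the last assertion, the centre of the enveloping algebra acts on the product by a character. Its $K$-finite vectors are therefore automorphic forms.
\end{proof}

\subsection{Satake parameters and cuspidal types}\label{S:types}

For a finite place $v\nmid n$, fix a uniformizer $\varpi$ and a lift $t_1$ of $\varpi^N$ to the local cover of $G_1$. Let $t_i$ be its conjugate in the $i$-th diagonal position. The $t_i$ are central in the covering torus, and the Weyl group permutes them. For the root $\alpha=e_i-e_j$, let $w_\alpha(t)$ and $h_\alpha(t)=w_\alpha(t)w_\alpha(1)^{-1}$ be the usual Steinberg elements. Since $t_iw_\alpha(1)t_i^{-1}=w_\alpha(\varpi^N)$, we have
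\begin{equation}\label{E:h}
h_\alpha(\varpi^N)=t_it_j^{-1}.
\end{equation}

Suppose that $\pi_v$ is a subquotient of the principal series attached to a genuine character $\xi$ of the centre of the covering torus. We put
\[
A_v(\pi)=\{\xi(t_1),\dots,\xi(t_r)\}.
\]
This multiset depends only on $\pi_v$ and is unchanged by twists. Multiplying $\pi$ by $\nu^z$ multiplies it by $q_v^{-Nz}$. If $\pi_v$ is unitary, then $A_v(\pi)^{-1}=\ol{A_v(\pi)}$. A representation of $\ol M$ has one such multiset for each block. By Lemma~\ref{L:EMTP}(2), an irreducible constituent of $[\pi_1]\bt\cdots\bt[\pi_k]$ has parameter $(A_v(\pi_1),\dots,A_v(\pi_k))$ for almost all $v$.

Two unitary cuspidal representations of $\ol{G_r}$ are \emph{of the same type} if they have the same character on $A_{G_r}$ and the same $A_v$ for almost all $v$. We identify a type $\tau$ with the closed span of all cuspidal subspaces in it, and call $r$ its \emph{rank}. It is a saturated space, about whose multiplicities we assume nothing. By Lemma~\ref{L:EMTP}, the cuspidal spectrum of $\ol M$ is the orthogonal sum of the spaces $\tau_1\bt\cdots\bt\tau_k$.

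\section{Exponents and Eisenstein series}

Our reference is \cite{MW95}, which is written for finite central covers.

\subsection{Exponents}

Let $\varphi$ be an automorphic form on a standard Levi subgroup $\ol L$, and let $P=MU$ be a standard parabolic subgroup of $L$. Let $\varphi_P$ be the constant term, multiplied by $\delta_P^{-1/2}$. The cuspidal projection of $m\mapsto\varphi_P(mg)$ is a finite sum of polynomials in the $\log\nu(m_i)$ times vectors in spaces
\[
\tau_1\nu^{x_1}\bt\cdots\bt\tau_k\nu^{x_k},\qquad x_i\in\R .
\]
The sequences $e=(\tau_1\nu^{x_1},\dots,\tau_k\nu^{x_k})$ which occur, for some $P$ and $g$, are the \emph{exponents} of $\varphi$. The \emph{centre} of such a sequence, or of a multiset, is $\sum r_ix_i/\sum r_i$, where $r_i$ is the rank of $\tau_i$. Its \emph{length} is $k$.

The exponents of the restrictions of $\varphi$ to a block of $L$ are exactly the corresponding parts of the exponents of $\varphi$. Indeed, this can be checked on $\ol{L^\flat}$, where a $K$-finite form is a finite sum of products of forms on the blocks. We use the following standard facts.

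\smallskip\noindent\textbf{(E1)} \cite[I.3, I.4.11]{MW95}. A non-zero automorphic form has at least one exponent, and only finitely many. Suppose that $A_L$ acts on it by a unitary character. Then it is square-integrable if and only if, in every exponent and in every block of $L$, each non-empty proper initial part has negative centre.

\smallskip\noindent\textbf{(E2)} \cite[II.2, III.2--3, VI.1]{MW95}. The discrete spectrum of $\ol{G_r}$ is an orthogonal sum of invariant subspaces indexed by multisets $X$. The exponents of the forms in the $X$-part are orderings of $X$. If the $X$-part is non-zero, then $X$ is stable under $\tau\nu^x\mapsto\tau\nu^{-x}$.

\smallskip
Since the symmetry in (E2) is essential for us, we recall its origin. A bounded Weyl-invariant holomorphic function $\varrho$ of the spectral parameter acts on pseudo-Eisenstein series by multiplication. This gives a bounded operator, whose adjoint is attached to $\lambda\mapsto\ol{\varrho(-\bar\lambda)}$. The operator is thus normal, and it has eigenvalue $\varrho(\lambda)$ on square-integrable forms with support $\lambda$. Hence $\varrho(\lambda)=\varrho(-\bar\lambda)$ for all $\varrho$.

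We call a multiset \emph{discrete} if, after its centre is moved to $0$ by a real power of $\nu$, it indexes a non-zero part in (E2). A discrete multiset is symmetric about its centre, separately for each type.

\begin{lm}\label{L:divide}
A non-zero automorphic form $\varphi$ on $\ol{G_r}$ has an exponent which can be cut into consecutive blocks $B_1,\dots,B_k$ that are discrete and have non-increasing centres.
\end{lm}

\begin{proof}
For an exponent $e$, let $p_e$ be the piecewise linear function on $[0,r]$ with $p_e(0)=0$ and with slope $x_i$ on the $i$-th interval, of length $r_i$. Call the endpoints of these intervals the nodes of $e$. Let $\hat p_e$ be the least concave majorant of $p_e$. Choose $e$ so that $\int\hat p_e$ is maximal and, subject to this, the number of nodes with $p_e=\hat p_e$ is maximal. Cut $e$ at these nodes, and let $Q=LU$ be the corresponding parabolic subgroup. The centres of the blocks are the slopes of $\hat p_e$, so they do not increase.

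Consider the generalized $A_L$-eigencomponent of $\varphi_Q$ in which $e$ occurs. Each of its exponents $e'$ is an exponent of $\varphi$, and $p_{e'}=p_e$ at the cuts. Hence $\hat p_{e'}\ge\hat p_e$. By the choice of $e$, equality holds, and $p_{e'}<\hat p_e$ at all other nodes of $e'$. By (E1), the coefficients of the logarithmic monomials in this component are square-integrable once the centre of each block is moved to $0$. One of these coefficients has the exponent $e$. Restricting it to the blocks shows that each $B_i$ is discrete.
\end{proof}

\subsection{Eisenstein series}

Let $\pi,\pi'$ be discrete representations of $\ol{G_r},\ol{G_{r'}}$, and let $\Pi\subset[\pi]\bt[\pi']$ be irreducible. Let $f$ be a $K$-finite section of the representation of $\ol{G_{r+r'}}$ induced from $\Pi$. Multiplying the first block by $\nu^z$ gives an Eisenstein series $E(f,z)$, and an intertwining operator $M(z)$ which interchanges the two blocks.

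\smallskip\noindent\textbf{(E3)} \cite[II.1.7, IV.1, VI.2.1]{MW95}; see also \cite{BL24}. Both $E(f,z)$ and $M(z)f$ are meromorphic. The cuspidal constant terms of $E(f,z)$ are sums indexed by the shuffles of an exponent of $\pi\nu^z$ with an exponent of $\pi'$. The trivial shuffle, in which all entries of $\pi\nu^z$ come first, contributes the constant terms of $f$, which are entire. The opposite shuffle contributes the constant terms of $M(z)f$.

\smallskip\noindent\textbf{(E4)} \cite[IV.3]{MW95}. If $\pi$ and $\pi'$ are cuspidal, then the poles of $M(z)f$ in $\re z>0$ are simple. Away from the poles, $M(z)f$ has at most polynomial growth in closed vertical strips in that half-plane.

\smallskip
We apply (E3) in the following form.
\begin{equation}\label{E:shuffle}
\parbox{0.86\textwidth}{Suppose that $M(z)f$ has a pole at $z_0$, and that different shuffles give different sequences at $z_0$. Then $E(f,z)$ has a pole at $z_0$, and its leading Laurent coefficient is a non-zero automorphic form whose exponents are non-trivial shuffles.}
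\end{equation}

\subsection{Poles from positivity}

For a large finite set $S$ of places put
\begin{gather*}
L^S(z,\pi\times\pi'^\vee)=\prod_{v\notin S}\ \prod_{\alpha\in A_v(\pi),\,\beta\in A_v(\pi')}(1-\alpha\beta^{-1}q_v^{-z})^{-1},\\
c^S(z;\pi,\pi')=\frac{L^S(Nz,\pi\times\pi'^\vee)}{L^S(Nz+1,\pi\times\pi'^\vee)} .
\end{gather*}
The product converges for large $\re z$, because the Satake parameters of unitary representations are bounded by a fixed power of $q_v$.

\begin{lm}\label{L:pole}
Let $S$ be sufficiently large, depending on $\Pi$.
\begin{enumerate}
\item The function $c^S(z;\pi,\pi')$ is meromorphic. If it has a pole at $z_0$, then so does $M(z)f$ for some $f$.
\item The abscissa of convergence $\sigma_S(\pi)$ of $L^S(z,\pi\times\pi^\vee)$ is at least $1/r$, and it does not increase with $S$. The function $c^S(z;\pi,\pi)$ has a pole at $\sigma_S(\pi)/N$. It is finite and non-zero at every larger real point.
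\end{enumerate}
\end{lm}

\begin{proof}
The Gindikin--Karpelevich formula for covers \cite{KP84,Gao18} gives the factor
\[
\frac{1-q_v^{-1}\xi(h_\alpha(\varpi^N))}{1-\xi(h_\alpha(\varpi^N))}
\]
for each inverted root $\alpha$. By \eqref{E:h}, on sections which are spherical outside $S$ we get $M(z)=c^S(z;\pi,\pi')M_S(z)$. The product $M_S(z)$ of the local operators at $S$ is meromorphic \cite{Li12}. It does not vanish identically at any point, as one sees from sections supported in the open cell and the density of the $K$-finite sections. This proves (1). It also shows, by iterating $L^S(z)=c^S(z/N)L^S(z+1)$, that $L^S$ is meromorphic.

For (2), the identity $A_v(\pi)^{-1}=\ol{A_v(\pi)}$ gives
\[
\log L^S(z,\pi\times\pi^\vee)=\sum_{v\notin S}\sum_{k\ge1}\frac{|\operatorname{tr}A_v(\pi)^k|^2}{k\,q_v^{kz}} .
\]
So $L^S$ has non-negative coefficients and no zeros in its half-plane of convergence. By Cauchy's identity, the coefficient of $q_v^{-rz}$ in the local factor is a sum of squared absolute values of Schur polynomials in $A_v(\pi)$. One of the terms is $|\det A_v(\pi)|^2=1$. Hence the series diverges at $z=1/r$. By Landau's lemma $L^S$ is singular at its abscissa, and the singularity is a pole because $L^S$ is meromorphic.
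\end{proof}

For large $S$, the number $\sigma_S$ is the same for any two given representations of a type $\tau$. We denote it by $\sigma_S(\tau)$, and we put $c^S_\tau(z)=c^S(z;\tau,\tau)$.

\section{Cuspidal supports of discrete representations}\label{S:support}

\subsection{Main result on supports}

\begin{thm}\label{T:seg}
For each type $\tau$, the number $s_\tau=\sigma_S(\tau)/N$ is independent of $S$ for large $S$. The discrete multisets are exactly the segments
\[
\{\tau\nu^{y},\tau\nu^{y+s_\tau},\dots,\tau\nu^{y+(l-1)s_\tau}\},\qquad y\in\R,\ l\ge1 .
\]
\end{thm}

When all entries have the same type $\tau$, we write $y$ for $\tau\nu^y$.

\subsection{Lengthening a support}

\begin{lm}\label{L:extend}
Let $X$ be a discrete multiset of a single type $\tau$, with centre $0$ and largest entry $x$. Let $S$ be sufficiently large, depending on $X$, and put $s=\sigma_S(\tau)/N$. Then there is an ordering $e$ of $X$, which is an exponent of a square-integrable form, with the following property. One can insert $x+s$ into $e$ and cut the result into discrete blocks $B_1,\dots,B_k$ with non-increasing centres, so that $B_1$ contains $x+s$ and at least one other entry.
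\end{lm}

\begin{proof}
Let $\pi$ be an irreducible subspace of the $X$-part in (E2), and let $\rho\subset\tau$ be irreducible. The constant term embeds $\pi$ in a representation induced from its cuspidal support. So $A_v(\pi)$ is the union of the $q_v^{-Ny}A_v(\rho)$ over $y\in X$, for almost all $v$. Hence
\[
c^S(z;\rho,\pi)=\prod_{y\in X}c^S_\tau(z-y).
\]
At $z_0=x+s$, the factors with $y=x$ have a pole. The other factors are finite and non-zero, by Lemma~\ref{L:pole}(2). So $M(z)f$ has a pole at $z_0$ for some section $f$ induced from a constituent of $[\rho]\bt[\pi]$.

The entry $x+s$ is larger than every entry of $X$, so its position determines the shuffle. By \eqref{E:shuffle} there is a non-zero automorphic form whose exponents arise by inserting $x+s$ into exponents of $\pi$, never in the first place. Apply Lemma~\ref{L:divide} to this form. The whole sequence has positive centre, so $B_1$ has positive centre. By (E1), an initial part of an exponent of $\pi$ has centre at most $0$. Hence $B_1$ contains $x+s$. As $x+s$ is not in the first place, $B_1$ contains another entry.
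\end{proof}

In the situation of the lemma we record one consequence:
\begin{equation}\label{E:noseg}
\text{if $k\ge2$, then $B_1$ is not a progression with step $s$.}
\end{equation}
Otherwise, deleting $x+s$ from $B_1$ would leave a progression $\{u,u+s,\dots,x\}$. Here $u\ge-x$, because $X$ is symmetric. This is a non-empty proper initial part of $e$ with non-negative centre, contrary to (E1).

\subsection{Proof of Theorem \ref{T:seg}}

\emph{Step 1: length two.} By (E1) and (E2), a discrete multiset of length two and centre $0$ has the form $\{\tau\nu^{-g/2},\tau\nu^{g/2}\}$ with $g>0$. Its only square-integrable ordering is the increasing one. Fix $\tau$, let $\Gamma$ be the set of such $g$, and put $s_S=\sigma_S(\tau)/N$. Lemma~\ref{L:extend} for $X=\{0\}$ gives $s_S\in\Gamma$ for large $S$.

Let $g\in\Gamma$, and apply the lemma to $X=\{-g/2,g/2\}$ with $S$ large. If $k=1$, then $\{-g/2,g/2,g/2+s_S\}$ is symmetric, so $g=s_S$. If $k=2$, then $B_1=\{-g/2,g/2+s_S\}$ and $B_2=\{g/2\}$. Comparing centres gives $g\le s_S$, and the discreteness of $B_1$ gives $g+s_S\in\Gamma$.

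In both cases $g\le s_S$ for all large $S$. Applied to $g+s_S$, this would give $g+s_S\le s_{S'}\le s_S$ for a large $S'\supset S$. So the second case cannot occur. Thus each $g\in\Gamma$ equals $s_S$ for all large $S$. Hence $s_S$ is eventually a constant $s_\tau$, and $\Gamma=\{s_\tau\}$.

\smallskip
Now let $l\ge3$, and assume that all discrete multisets of length less than $l$ are segments. Let $X$ be discrete, of length $l$ and centre $0$.

\smallskip
\emph{Step 2: $X$ has a single type.} Take a form in the $X$-part, and take its constant term along the maximal parabolic subgroup which splits off the last entry of one of its exponents. Apply Lemma~\ref{L:divide} to a non-zero restriction of this constant term to the first block. We obtain an exponent
\[
(B_1,\dots,B_k,\tau\nu^y)
\]
of the form, in which the $B_i$ are discrete with non-increasing centres. By (E1) the centre of $B_1$ is negative, so all the $B_i$ have negative centre. By induction each $B_i$ has a single type. If a type $\tau'\ne\tau$ occurred, the entries of $X$ of type $\tau'$ would therefore have negative centre. This contradicts (E2).

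\smallskip
\emph{Step 3: $X$ is a segment.} Write $s=s_\tau$, and apply Lemma~\ref{L:extend}. By induction and \eqref{E:noseg}, the block $B_1$ has length $l$ or $l+1$. Identify a multiset with the sum of the monomials $Y^y$ over its entries. Symmetry about $c$ then reads $X(Y)=Y^{2c}X(Y^{-1})$.

If $B_1$ has length $l+1$, then $B_1=X+Y^{x+s}$. Its extreme entries are $-x$ and $x+s$, so it is symmetric about $s/2$. Together with the symmetry of $X$, this gives
\[
(1-Y^s)X=Y^{-x}-Y^{x+s}.
\]
So $X$ is a segment.

If $B_1$ has length $l$, then $B_2=\{y\}$, where $y$ is the last entry of $e$. By (E1), $y>0$. The block $B_1=X-Y^y+Y^{x+s}$ again has extreme entries $-x$ and $x+s$, so its centre is $s/2$. Hence $y\le s/2$, and the two symmetries give
\[
(1-Y^s)X=Y^{-x}+Y^y-Y^{s-y}-Y^{x+s}.
\]
If $y=s/2$, then $X$ is a segment. Suppose that $y<s/2$. The coefficients on the right sum to zero in each class of exponents modulo $s$, and $y\not\equiv s-y$. So $y\equiv x$ modulo $s$, and
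\[
X=\{-x,-x+s,\dots,-y\}\cup\{y,y+s,\dots,x\}.
\]

We have shown that a discrete multiset of length $l$ and centre $0$ which is not a segment has an entry in the interval $(0,s/2)$. But in the last case $B_1$, moved to centre $0$, is
\[
\{-x-\tfrac s2,\dots,-y-\tfrac s2\}\cup\{y+\tfrac s2,\dots,x+\tfrac s2\}.
\]
This is discrete of length $l$. It is not a segment, since its middle gap is $2y+s$, and it has no entry in $(0,s/2)$. So the last case does not occur, and the induction is complete.

\smallskip
\emph{Step 4: all segments are discrete.} Apply Lemma~\ref{L:extend} to a discrete segment of length $l$. The block $B_1$ is a segment by the previous steps, so $k=1$ by \eqref{E:noseg}. Hence the segment of length $l+1$ is discrete. \qed

\smallskip
Let $\cD(\tau,l)$ be the part of the discrete spectrum indexed by the segment of type $\tau$, length $l$ and centre $0$. It is non-zero and saturated, and $\cD(\tau,1)=\tau$. Theorem~\ref{T:seg} gives the decomposition in Theorem~\ref{T:2}(2).

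\section{Multiplicity one}\label{S:mult}

Fix a type $\tau$ of rank $r_0$, and put $s=s_\tau$.

\subsection{The top residue}

Consider the operator $M(z)$ attached to $\tau\bt\tau$. At a pole $z_0$ with $\re z_0>0$, the residue of the Eisenstein series has the single exponent $(\tau\nu^{-z_0/2},\tau\nu^{z_0/2})$, up to an overall power of $\nu$. It is square-integrable by (E1). By Theorem~\ref{T:seg}, the only pole in $\re z>0$ is therefore $z_0=s$. It is simple by (E4).

Let $L$ be a standard Levi subgroup with blocks of sizes $l_1r_0,\dots,l_kr_0$. Let $P\subset L$ be the standard parabolic subgroup whose blocks all have size $r_0$. Let $I$ be the space of $K$-finite automorphic sections induced from $\tau\bt\cdots\bt\tau$ to $\ol L$. The spectral parameter $\lambda$ lies in the complexification of the Euclidean space of vectors with sum zero on each block of $L$. Let $W=\prod_iS_{l_i}$, with longest element $w_0$. We use the coordinates $z_\alpha=\la\lambda,\alpha^\vee\ra$, where $\alpha$ runs over the simple roots. Let $\lambda^0$ be the point where all $z_\alpha$ equal $s$.

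The operators $M(w,\lambda)$ are products of rank one operators. In the region where all $\re z_\alpha\ge3s/4$, every non-simple positive root has real part greater than $s$. So in this region the only singularities of $M(w,\lambda)$, and hence of $E(f,\lambda)$, are simple poles along the hyperplanes $z_\alpha=s$. Only $M(w_0,\lambda)$ can be singular along all of them. Put
\[
E_L^*f=\lim_{\lambda\to\lambda^0}\prod_\alpha(z_\alpha-s)\,E(f,\lambda),\qquad M_L^*f=\lim_{\lambda\to\lambda^0}\prod_\alpha(z_\alpha-s)\,M(w_0,\lambda)f .
\]
The only cuspidal constant term of $E_L^*f$ is $(E_L^*f)_P=M_L^*f$, with exponent $-\lambda^0$. So $E_L^*f$ is square-integrable.

Let $\cD_L$ be the space of $K$-finite square-integrable automorphic forms on $\ol L$ whose exponents are, in each block, orderings of the segment of type $\tau$ and centre $0$.

\begin{prop}\label{P:top}
We have $\cD_L=E_L^*(I)$. In particular, a non-zero $\varphi\in\cD_L$ has the single exponent $-\lambda^0$, with no logarithmic terms. There is a constant $c_L\ne0$ such that
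\begin{equation}\label{E:pair}
\la f,\varphi_P\ra=c_L\,\la E_L^*f,\varphi\ra\qquad(f\in I,\ \varphi\in\cD_L).
\end{equation}
\end{prop}

\begin{proof}
Let $h$ be an entire function of $\lambda$ which decreases rapidly in vertical strips. Let $\theta(h,f)=\int h(\lambda)E(f,\lambda)\,d\lambda$ be the pseudo-Eisenstein series, the integral being over a vertical contour far inside the positive chamber. By \cite[II.2.1]{MW95}, with suitable measures,
\begin{equation}\label{E:inner}
\la\theta(h,f),\theta(h',f')\ra=\int\sum_{w\in W}h(\lambda)\,\ol{h'(-w\bar\lambda)}\,\la M(w,\lambda)f,f'\ra\,d\lambda .
\end{equation}
For $t\ge0$ put $h_t(\lambda)=h(\lambda)\exp\big(t(\lambda,\lambda)-t(\lambda^0,\lambda^0)\big)$, where $(\ ,\ )$ is the standard bilinear form.

Replace $h$ by $h_t$ in \eqref{E:inner}, and move each contour to $\re z_\alpha=3s/4$. This is allowed by (E4). We get a sum of integrals, in each of which every coordinate is either equal to $s$ or has real part $3s/4$. The fundamental weights have non-negative inner products. So on each contour other than the point $\lambda^0$ we have
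\[
\re(\lambda,\lambda)\le(\re\lambda,\re\lambda)<(\lambda^0,\lambda^0).
\]
Since $-w_0\lambda^0=\lambda^0$, it follows that
\begin{equation}\label{E:limit}
\lim_{t\to\infty}\la\theta(h_t,f),\theta(h',f')\ra=c_L\,h(\lambda^0)\,\ol{h'(\lambda^0)}\,\la M_L^*f,f'\ra=c_L\,h(\lambda^0)\,\la E_L^*f,\theta(h',f')\ra ,
\end{equation}
where $c_L\neq0$ depends only on the measures.

By \eqref{E:inner}, the inner product $\la\theta(h_t,f),\theta(h_{t'},f)\ra$ depends only on $t+t'$. By \eqref{E:limit} it has a limit as $t+t'\to\infty$. Hence $\theta(h_t,f)$ converges in $L^2$. Both the limit and $E_L^*f$ are orthogonal to the pseudo-Eisenstein series of all other cuspidal data. As pseudo-Eisenstein series are dense, \eqref{E:limit} shows that the limit is $c_Lh(\lambda^0)E_L^*f$.

Let $\varphi\in\cD_L$. Unfolding gives
\[
\la\theta(h,f),\varphi\ra=\sum_{w\in W}(\partial_wh)(w\lambda^0),
\]
where the $\partial_w$ are differential operators with constant coefficients, determined by $f$ and the cuspidal part of $\varphi_P$. Thus $\la\theta(h_t,f),\varphi\ra$ is a polynomial in $t$. It converges, so it is constant. Therefore
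\[
\la\theta(h,f),\varphi\ra=c_L\,h(\lambda^0)\,\la E_L^*f,\varphi\ra\qquad\text{for all $h$ and $f$.}
\]
This shows that $\varphi$ has only the exponent $-\lambda^0$, without logarithms, and it gives \eqref{E:pair}. If $\varphi$ is orthogonal to $E_L^*(I)$, then $\varphi_P=0$, and $\varphi=0$ by (E1). Forms with given $K$-types and infinitesimal characters make up a finite-dimensional space, so $\cD_L=E_L^*(I)$.
\end{proof}

\subsection{Irreducibility up to twist}

\begin{prop}\label{P:min}
For every irreducible $\pi\subset\cD(\tau,l)$, we have $\cD(\tau,l)=[\pi]$.
\end{prop}

\begin{proof}
Put $\cV_1=[\pi]$, and suppose that its orthogonal complement $\cV_2$ in $\cD(\tau,l)$ is non-zero. Both spaces are saturated. Let $G=G_{2lr_0}$, and let $Q=LU$ be its standard parabolic subgroup with two equal blocks. Let $P$ be the standard parabolic subgroup of $G$ with blocks of size $r_0$. Choose an irreducible $\pi'\subset\cV_2$ and an irreducible $\Pi\subset[\pi]\bt[\pi']$. We have
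\[
c^S(z;\pi,\pi')=\prod_{1\le i,j\le l}c_\tau^S\big(z+(i-j)s\big).
\]
At $z=ls$ one factor has a pole, and the others are finite and non-zero. By Lemma~\ref{L:pole}, $M(z)f$ has a pole at $ls$ for some section $f$ induced from $\Pi$.

By Proposition~\ref{P:top} for $L$, we can write $f=E_L^*f'$, where $f'$ is a section induced from $P$ to $G$ and $E_L^*$ is applied to its values along $\ol L$. Put $\varphi=E_G^*f'$. The longest element for $G$ is the product of the block interchange and the longest element for $L$, and the lengths add. On constant terms along $P$, the block interchange acts as a product of rank one operators at the arguments $z+(i-j)s$. Only one of these is singular at $z=ls$. So the pole of $M(z)f$ is simple, and its residue has the same cuspidal constant terms as $\varphi_Q$. By (E1),
\[
\varphi_Q=\operatorname*{Res}_{z=ls}M(z)f\ne0,
\]
where we normalize the twist so that the central character is unitary.

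Thus $f$ takes values in $\cV_1\bt\cV_2$, while $\varphi_Q$ takes values in $\cV_2\bt\cV_1$. These spaces are orthogonal by Lemma~\ref{L:EMTP}(1). Using \eqref{E:pair} first for $G$ and then for $L$, we get
\[
c_G\,\|\varphi\|^2=\la f',\varphi_P\ra=c_L\,\la f,\varphi_Q\ra=0 .
\]
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T:1}}

We first separate the spaces $\cD(\tau,l)$. Let $\pi\subset\cD(\tau,l)$ and $\pi'\subset\cD(\tau',l')$ be irreducible representations of the same group, with $A_v(\pi)=A_v(\pi')$ for almost all $v$. We claim that $\tau=\tau'$, and hence that $l=l'$.

Suppose that $\tau\ne\tau'$. For large $S$ we have $c^S(z;\pi,\pi')=c^S(z;\pi,\pi)$. By Lemma~\ref{L:pole}, some $M(z)f$ has a pole at a real point $z_0>0$. By Proposition~\ref{P:top}, each of $\pi$ and $\pi'$ has one exponent, namely its segment in increasing order. The types of the entries determine a shuffle. So \eqref{E:shuffle} gives a non-zero automorphic form whose exponents are non-trivial shuffles of two increasing segments, with centres $z_0$ and $0$.

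By Lemma~\ref{L:divide} and Theorem~\ref{T:seg}, one of these shuffles is cut into segments with non-increasing centres. Each of these segments has a single type. Two of them of the same type would have increasing centres, so there are just two. The one with centre $z_0$ must come first. So the shuffle is trivial, which is a contradiction. This proves the claim.

It follows that different spaces $\cD(\tau,l)$ have no isomorphic constituents. Each is multiplicity free, by Proposition~\ref{P:min} and Lemma~\ref{L:twist}. Hence the discrete spectrum is multiplicity free.

Now let $\pi_v\simeq\pi'_v$ for almost all $v$. By the claim, $\pi$ and $\pi'$ lie in the same $\cD(\tau,l)$, so $\pi'=\pi\chi$ for a twist $\chi$. With $d$ as in Lemma~\ref{L:twist}, the Hecke character $\chi^{rn/d}$ is trivial at almost all places, hence trivial. The proof of that lemma now gives $\pi'=\pi$. \qed

\section{Highest Bernstein--Zelevinsky derivatives and wavefront sets}\label{S:der}

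It remains to show that $1/s_\tau$ is an integer, and to prove Theorem~\ref{T:3}.

\subsection{Derivatives of unitary representations}

Fix a finite place $v$. In this subsection all groups are local. Let $P_m\subset G_m$ be the mirabolic subgroup, with unipotent radical $V_m$ and standard character $\theta_m$. We use the normalized functors $\Phi^\pm$ and $\Psi^\pm$ of \cite[\S3]{BZ77}, which are set up for covers in \cite[\S3.3]{GWZ26}. The $k$-th derivative of $\pi_v$ is $\pi_v^{(k)}=\Psi^-(\Phi^-)^{k-1}\pi_v$. The \emph{depth} of $\pi_v$ is the largest $k$ with $\pi_v^{(k)}\neq0$.

Let $\zeta$ be a lift of the scalar $\varpi^N$ in $G_m$. It is central. We say that an eigenvalue of $\zeta$ has \emph{weight} $y$ if its absolute value is $\nu(\zeta)^y$.

\begin{lm}\label{L:unit}
Let $\pi_v$ be an irreducible unitary representation of $\ol{G_r}$, and let $0<k<r$. All weights of $\pi_v^{(k)}$ are at least $-1/2$. If $k$ is the depth, then $\pi_v^{(k)}\nu^{1/2}$ is unitarizable, so all weights equal $-1/2$.
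\end{lm}

\begin{proof}
Let $\eta$ be a smooth unitarizable representation of $\ol{P_{m+1}}$, and write $V=V_{m+1}$ and $\theta=\theta_{m+1}$. For a compact open subgroup $V_0\subset V$, let $e_{V_0}$ and $e_{V_0,\theta}$ be the projections onto the invariant and the $\theta$-equivariant vectors.

We first show that $\Phi^-\eta$ is unitarizable. The Fourier transform of $u\mapsto\la\eta(u)w,w'\ra$ is a measure on the dual of $V$. It is invariant under a compact open subgroup of $G_m$, and $G_m$ acts transitively on the non-trivial characters. So it has constant density near $\theta$. This density is
\[
\la w,w'\ra_\theta=\operatorname{vol}(V_0)\,\la e_{V_0,\theta}w,w'\ra\qquad(V_0\text{ large}).
\]
It defines a positive definite form on the $(V,\theta)$-coinvariants, and $\ol{P_m}$ multiplies it by $\nu$. So it is invariant on $\Phi^-\eta$, which is the space of coinvariants multiplied by $\nu^{-1/2}$.

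Now take $\eta=(\Phi^-)^{k-1}\pi_v$ and $m=r-k$, so that $\pi_v^{(k)}=\eta_V\,\nu^{-1/2}$. Suppose that the image of $w$ in $\eta_V$ is an eigenvector of $\zeta$, with eigenvalue $\beta$. Then $e_{V_0}(\zeta-\beta)w=0$ for all large $V_0$. Since $\zeta^{-j}V_0\zeta^j\supset V_0$ for $j\ge0$, it follows that $e_{V_0}\zeta^j(\zeta-\beta)w=0$. Hence
\[
e_{V_0}\zeta^jw=\beta^je_{V_0}w\qquad(j\ge0).
\]
The left side is bounded, and $e_{V_0}w\ne0$. So $|\beta|\le1$, which is the first assertion. If $k$ is the depth, then $\Phi^-\eta=0$. So $V$ acts trivially on $\eta$, and $\pi_v^{(k)}\nu^{1/2}=\eta$.
\end{proof}

\subsection{Global derivatives}

Let $\pi$ be the space of smooth vectors of a discrete representation of $\ol{G_r}$, and let $\varphi\in\pi$. For $1\le k\le r$, take the normalized constant term of $\varphi$ along the parabolic subgroup of type $(r-k,k)$. Let $\varphi^{(k)}$ be its Whittaker coefficient along the second block. The functional $\varphi\mapsto\varphi^{(k)}(1)$ factors through $\pi_v^{(k)}$ for every finite $v$.

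Successive Fourier expansions along the columns, as in \cite{Sha74,PS79}, express $\varphi(g)$ as a sum of terms $\varphi^{(k)}(\gamma g)$ with $\gamma\in P_r(F)$, up to the normalizing factors. In particular some $\varphi^{(k)}$ is non-zero on $\pi$. We call the largest such $k$ the \emph{global depth}.

\begin{lm}\label{L:depth}
For every finite place $v$, the depth of $\pi_v$ equals the global depth of $\pi$.
\end{lm}

\begin{proof}
Let $k_0$ be the global depth. The local depth is at least $k_0$. Suppose that it is larger. Then
\[
\eta=(\Phi^+)^{k_0}(\Phi^-)^{k_0}\pi_v
\]
is a non-zero subrepresentation of $\pi_v$ under the local mirabolic group, and its derivatives of order at most $k_0$ vanish. Write $\pi=\pi_v\otimes\pi^v$. The subspace $\eta\otimes\pi^v$ is stable under the ad\`elic mirabolic group. For $\varphi$ in this subspace, all the $\varphi^{(k)}$ therefore vanish on that group. So $\varphi(1)=0$.

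The subspace is also stable under the cover of $G_r(\A^v)$, so each such $\varphi$ vanishes on that cover. Since $G_r(F)$ is dense in $G_r(F_v)$, it follows that $\varphi=0$. This is a contradiction.
\end{proof}

\subsection{Proofs of Theorems \ref{T:2} and \ref{T:3}}

Write $s=s_\tau$. Call $j\ge1$ \emph{generic} if $\cD(\tau,j)$ has a non-zero Whittaker coefficient. By Proposition~\ref{P:min}, this holds for all of its irreducible constituents or for none.

Let $\pi\subset\cD(\tau,l)$ be irreducible, and put $r=lr_0$. By Proposition~\ref{P:top}, its constant term of type $(r-k,k)$ vanishes unless $k=jr_0$ for an integer $j$. For $0<j<l$ it is non-zero, and it takes values in
\[
\cD(\tau,l-j)\nu^{-js/2}\ \bt\ \cD(\tau,j)\nu^{(l-j)s/2}.
\]
So $\varphi\mapsto\varphi^{(jr_0)}$ is non-zero on $\pi$ exactly when $j$ is generic. In that case, if $j<l$, restriction to the first block gives for each finite $v$ a non-zero equivariant map
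\begin{equation}\label{E:map}
\pi_v^{(jr_0)}\longrightarrow\cD(\tau,l-j)\nu^{-js/2}.
\end{equation}
Hence $-js/2$ is a weight of $\pi_v^{(jr_0)}$.

Taking $l=j+1$ and using Lemma~\ref{L:unit}, we see that every generic $j$ satisfies $js\le1$. For arbitrary $l$, let $j$ be the largest generic integer with $j\le l$. By Lemma~\ref{L:depth}, the depth of $\pi_v$ is $jr_0$. By the second part of Lemma~\ref{L:unit},
\begin{equation}\label{E:dich}
\text{either }j=l\text{ or }js=1 .
\end{equation}
For $l>1/s$ the first alternative is impossible. Therefore
\[
n(\tau):=1/s_\tau
\]
is a positive integer. By Lemma~\ref{L:pole}(2), $n(\tau)\le r_0N$. Together with Theorem~\ref{T:seg}, Propositions~\ref{P:top} and~\ref{P:min}, and Lemma~\ref{L:twist}, this proves Theorem~\ref{T:2}.

By \eqref{E:dich}, $l$ is generic if and only if $l\le n(\tau)$, and the depth of $\pi_v$ is $r_0\min(l,n(\tau))$. Now let $v\nmid n$, and write $\pi_v=Z(\mathfrak m)$ in the Zelevinsky classification. We use \cite[Theorems 5.1 and 6.2]{GWZ26}. They give a multisegment $\mathfrak m^-$ with two properties. The socle of the highest derivative of $Z(\mathfrak m)$ is a sum of twists of $Z(\mathfrak m^-)$. The set $\WF(Z(\mathfrak m))$ consists of one partition, namely the depth followed by the partition attached to $Z(\mathfrak m^-)$.

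If $l\le n(\tau)$, the depth is $r$ and there is nothing more to prove. Suppose that $l>n(\tau)$. The highest derivative has finite length, and it is semisimple by Lemma~\ref{L:unit}. By \eqref{E:map}, $Z(\mathfrak m^-)$ is therefore a local component of $\cD(\tau,l-n(\tau))$, up to a character. The formula in Theorem~\ref{T:3} follows by induction on $l$. \qed

\subsection{Some remarks}\label{S:remarks}

The integer $n(\tau)$ can be read off from the Satake parameters. For large $S$, the series $L^S(z,\tau\times\tau^\vee)$ has abscissa of convergence $N/n(\tau)$, and it has a simple pole there. For $r_0=1$ this series is $\zeta_F^S(z)$. So $n(\tau)=N$, and we recover the theta representations of \cite{KP84}.

Suppose that, for almost all $v$, the multiset $A_v(\tau)$ agrees up to a scalar of absolute value one with the Satake parameter of a representation $\mathrm{Speh}(\rho,b)$ of the linear group. By \cite{JS81} the abscissa is then $b$. Hence $n(\tau)=N/b$, and in particular $b$ must divide $N$. The expected Shimura correspondence predicts such a lift for every $\tau$, and so predicts that $n(\tau)$ always divides $N$. We have not constructed the lift. Theorems~\ref{T:1}--\ref{T:3} do not depend on it.

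\end{document}
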